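\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T^3}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\Om}{\Omega}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\epsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Two-phase flows with surface tension]{Global weak solutions of the two-phase Navier--Stokes equations with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two immiscible viscous incompressible fluids on the three-dimensional torus, separated by an interface with surface tension. For large data, global solutions have been available only in a relaxed sense, in which a varifold replaces the interface. We prove that every smooth initial datum has infinitely many global weak solutions whose capillary force is the mean curvature of the actual interface. They have bounded energy and satisfy the energy equality after an arbitrarily short initial layer. Some energy is gained in that layer. If the fluids have the same density and viscosity, the gain is arbitrarily small, and a dense set of finite-energy data has infinitely many global solutions satisfying the energy equality at all times.
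\end{abstract}
\maketitle

\section{Introduction}

Drops, bubbles and emulsions are described by the Navier--Stokes equations for two fluids, coupled through an interface that moves with the flow and resists stretching. On $\T=\mathbb R^3/\mathbb Z^3$, with the surface tension coefficient normalized to one, the system is
\begin{equation}\label{ns}
\begin{cases}
\p_t(\rho u)+\dv(\rho u\otimes u)-\dv(2\mu Du)+\na p=\mathbf H\,\mathcal H^2|_{\p\Om(t)},\\
\p_t\chi+\dv(\chi u)=0,\qquad \dv u=0,\\
u(0)=u_0,\qquad \Om(0)=\Om_0 .
\end{cases}
\end{equation}
Here $\chi$ is the indicator function of the region $\Om(t)$ filled by the first fluid, $\mathbf H$ is the mean curvature vector of its boundary, and $Du$ is the symmetric gradient. The density $\rho$ and the viscosity $\mu$ equal positive constants $\rho_+,\mu_+$ in $\Om(t)$ and $\rho_-,\mu_-$ outside. The fluids are called \emph{matched} if $\rho_+=\rho_-$ and $\mu_+=\mu_-$.

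For a set of finite perimeter $P(\Om)$, with reduced boundary $\p^*\Om$ and normal $n$, put
\[
T_\Om(\vp)=\int_{\p^*\Om}(\Id-n\otimes n):\na\vp\,d\mathcal H^2 .
\]
A \emph{global weak solution} consists of a divergence-free $u\in L^\infty_{loc}([0,\infty);L^2)\cap L^2_{loc}([0,\infty);H^1)$ and an indicator function $\chi\in L^\infty_{loc}([0,\infty);BV)$ such that the transport equation and its initial condition hold in distributions, and
\begin{multline}\label{weak}
\int_0^\infty\!\!\int\big(-\rho u\cdot\p_t\vp-\rho u\otimes u:\na\vp+2\mu Du:D\vp\big)\,dx\,dt\\
+\int_0^\infty T_{\Om(t)}(\vp)\,dt=\int\rho_0u_0\cdot\vp(0)\,dx
\end{multline}
for all divergence-free $\vp\in C_c^\infty([0,\infty)\times\T)$. Classical solutions conserve
\[
\E(t)=\frac12\int\rho|u|^2\,dx+P(\Om(t))+\int_0^t\!\!\int2\mu|Du|^2\,dx\,ds .
\]

Classical solutions exist for a short time, and globally near equilibria (see, e.g., \cite{DS,PS,KPW}). Without surface tension, Nouri and Poupaud \cite{NP} constructed global weak solutions. With surface tension, their existence for large data is a well-known open problem, even for matched fluids \cite{Ab,AG}. The obstacle is that $T_\Om$ is not continuous under weak convergence in $BV$. Approximate interfaces may wrinkle or collapse onto each other, and the lost area still exerts a force.

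A second line of work therefore relaxes the problem. Plotnikov \cite{Pl}, for planar non-Newtonian fluids, and Abels \cite{Ab} constructed varifold solutions, in which $T_\Om$ is replaced by the first variation of a varifold that may be larger than $\p^*\Om$. Fischer and Hensel \cite{FH} proved weak-strong uniqueness for such solutions. Abels and R\"oger \cite{AR} recovered the actual interface after adding a Mullins--Sekerka diffusion to the transport equation. To our knowledge, no global existence result for (\ref{weak}) itself covers general large data.

There is an analogy with the non-resistive MHD equations. Like the magnetic field, the interface is frozen into the fluid, has no diffusion, and pushes back when stretched. Jiu, Suo, Wu and Yu \cite{JSWY} solve the MHD equations at low regularity by an approximation in which the Lorentz force and the stretching term still cancel. The undiffused field is then controlled through the dissipation of the velocity alone, on an interval where the time integral of the velocity gradient is small. We use a scheme with similar features to produce global smooth solutions of (\ref{ns}) up to a small error. Removing the error takes a further mechanism, which is special to surfaces in three dimensions.

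A \emph{smooth set} is an open subset of $\T$ bounded by a nonempty smooth closed surface. Our main result is the following.

\begin{thm}\label{main}
Let $u_0\in C^\infty(\T)$ be divergence-free and let $\Om_0$ be a smooth set. There is a number $\Lambda_0\ge0$, with
\[
\Lambda_0<\infty\quad\text{for general fluids},\qquad \Lambda_0=0\quad\text{for matched fluids},
\]
such that for every $\Lambda>\Lambda_0$ and $\tau>0$, (\ref{ns}) has a global weak solution with
\begin{gather*}
u\in C([0,\infty);H^1),\quad \chi\in C([0,\infty);L^1),\quad P(\Om(\cdot))\in C([0,\infty)),\\
\E(t)\le\E(0)+\Lambda\quad\text{for }t\ge0,\qquad \E(t)=\E(0)+\Lambda\quad\text{for }t\ge\tau .
\end{gather*}
Moreover, there are infinitely many such solutions that coincide on $[0,\tau]$.
\end{thm}

\begin{cor}\label{dense}
Let the fluids be matched. Consider the pairs $(u_0,\Om_0)$ with $u_0\in L^2$ divergence-free, $0<|\Om_0|<1$ and $P(\Om_0)<\infty$, with the distance
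\[
\|u_0-\wt u_0\|_{L^2}+|\Om_0\triangle\wt\Om_0|+|P(\Om_0)-P(\wt\Om_0)| .
\]
For a dense set of these data, (\ref{ns}) has infinitely many global weak solutions with $\E(t)=\E(0)$ for all $t\ge0$.
\end{cor}

Theorem \ref{main} solves the existence problem for (\ref{weak}) in the energy class. It does not give the sharp inequality $\E(t)\le\E(0)$ for every datum. Corollary \ref{dense} gives that inequality for a dense set of data, and shows that it does not imply uniqueness.

The error is removed by an iteration in the style of Nash \cite{Na} and De Lellis and Sz\'ekelyhidi \cite{DLS}, in which the transport equation is always solved exactly. Each step rests on three observations.
\begin{enumerate}
\item Up to a pressure, any force with zero resultant can be nearly balanced by finitely many struts under compression.
\item A curve in $\T$ has zero $H^1$ capacity. Hence a thin finger can be drawn out of the interface along each strut, at negligible cost in area and in dissipation.
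\item A strongly corrugated ribbon on this finger acts as a strut under compression. Its strength can be varied in time by a velocity that is small in $H^1$.
\end{enumerate}
The areas added at successive steps are summable, and each step displaces very little volume. As a result no area is lost in the limit.

Several ingredients have precedents. Wiedemann \cite{Wi} used convex integration to prove existence for the Euler equations with an initial gain of energy, and Corollary \ref{dense} parallels the density theorem of \cite{SW}. Convex integration with an exactly transported field was developed for ideal MHD in \cite{EPP,GS}. The first observation is the duality behind Michell trusses \cite{BGS}, and the use of closed geodesics recalls Mikado flows \cite{DaS}. Trading a stress that is small in $L^1$ for an $L^\infty$ bound on the strain is related to energy-variational solutions \cite{ALR}.

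Section \ref{gen} proves the existence part of Theorem \ref{main} for general fluids. Section \ref{mat} shows that $\Lambda_0=0$ for matched fluids. Section \ref{non} proves non-uniqueness and Corollary \ref{dense}, and Section \ref{diss} discusses what remains open. The appendix collects the tools.

\section{Proof of the existence part in Theorem \ref{main} for general fluids}\label{gen}

By Galilean invariance we assume $\int\rho_0u_0=0$. Forces are measured by
\[
\|f\|_*=\sup_{\vp\in\K}\langle f,\vp\rangle,\qquad
\K=\Big\{\vp\in C^\infty:\ \dv\vp=0,\ \int\vp=0,\ \|D\vp\|_{L^\infty}\le1\Big\},
\]
where $\|D\vp\|_{L^\infty}$ refers to the operator norm. Let $I=[0,1/2]$. For $0\le a\in C_c^\infty((0,1/2))$ and a curve $\gamma\in C^2(I;\T)$, define
\begin{equation}\label{strut}
\langle B[a,\gamma],\vp\rangle=-\int_Ia\,\gamma'\cdot D\vp(\gamma)\gamma'\,ds=\int_I(a\gamma')'\cdot\vp(\gamma)\,ds .
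\end{equation}
If $\gamma(s)=x_0+s\xi$ with $|\xi|=1$, we call $B[a,\gamma]$ a \emph{strut} of mass $\int a$.

A \emph{motion} is a pair $(u,\Om)$, where $u\in C^1((0,\infty);C^\infty(\T))$ is divergence-free and $\Om(t)$ is a smooth set carried by $u$. Its mean velocity and its residual are
\[
m=\frac{\int\rho u}{\int\rho},\qquad r=\rho(\p_tu+u\cdot\na u-\dot m)-\dv(2\mu Du)+T_\Om .
\]
The residual is a vector measure with zero total mass. It is locally bounded and weakly continuous in $t$, hence continuous in $\|\cdot\|_*$ by Lemma \ref{test}. For a motion, the kinetic term in $\E$ is computed with $u-m$ in place of $u$. These conventions reflect the change of frame
\begin{equation}\label{frame}
(u,\Om)\mapsto\big(u(t,\cdot+Y(t))-m(t),\ \Om(t)-Y(t)\big),\qquad \dot Y=m,
\end{equation}
which makes $m$ vanish, translates $r$ and preserves $\E$.

For two motions put
\[
d(t)=\|\wt u-u\|_{H^1}+\|\p_t(\wt u-u)\|_{L^1}+|\wt\Om\triangle\Om| .
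\]
If $d(t)\le1$, then $\rho(\p_tu+u\cdot\na u)$ and $\mu Du$ change by at most $C(t)d(t)$ in $L^1$. Here $C(t)$ is continuous and depends only on $(u,\Om)$. Since $\dot m\int\rho=\int\rho(\p_tu+u\cdot\na u)$, we get
\begin{equation}\label{stab}
\|\wt r-r-(T_{\wt\Om}-T_\Om)\|_*\le C(t)\,d(t).
\end{equation}
The kinetic energy and the dissipation rate also change by at most $C(t)d(t)$.

\begin{prop}\label{step}
Let $(u,\Om)$ be a motion. Let $b$ and $\delta$ be positive continuous functions on $(0,\infty)$ with $2\|r\|_*\le b$. Then there is a motion $(\wt u,\wt\Om)$ such that, for all $t>0$,
\[
d+\|\wt r\|_*+|P(\wt\Om)-P(\Om)-b|\le\delta .
\]
\end{prop}

The next three subsections prove this proposition. The last two iterate it.

\subsection{Drawing a finger}

\begin{lemma}\label{finger}
Let $(u,\Om)$ be a motion, with flow $X_t$ normalized by $X_{t_*}=\mathrm{id}$. Let $L=\{x_0+s\xi:s\in\mathbb R\}$, $|\xi|=1$, be a closed geodesic that meets $\p\Om(t_*)$, and does so only transversally. Let $\theta\in C_c^\infty((0,\infty))$ and $\delta>0$, and let $L_\delta$ be the $\delta$-neighborhood of $L$. There is a motion $(\wt u,\wt\Om)$ with the following properties.
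\begin{enumerate}
\item It differs from $(u,\Om)$ only for $t\in\operatorname{supp}\theta$ and inside $X_t(L_\delta)$. Also $\wt u=u$ whenever $\dot\theta=0$.
\item $d+\|T_{\wt\Om}-T_\Om\|_*+|P(\wt\Om)-P(\Om)|\le\delta$ for all $t$.
\item There is a smooth volume-preserving embedding $\Xi(s,z,y)$ of a box $I\times(-c,c)^2$ into $L_\delta$ such that $(X_t\circ\Xi)^{-1}(\wt\Om(t))=\{z<0\}$ whenever $\theta(t)=1$.
\item On the axis $z=y=0$, we have $|\na\Xi^T\na\Xi-\Id|\le\delta$, and $\Xi$ is within $\delta$ of $x_0+s\xi$ in $C^2(I)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell\ge1$ be the length of $L$. Near $L$ use orthonormal coordinates $x_0+s\xi+y_1e_1+y_2e_2$, with $s\in\mathbb R/\ell\mathbb Z$ and $\bar y=(y_1,y_2)$.

Choose a smooth radial function $f_0$, compactly supported in the unit disc, with $\int f_0=0$, which decreases from $\ell+3$ to $1/2$ with nonzero derivative on some interval of radii. We can make $\|\na f_0\|_{L^2}$ as small as we wish. Indeed, the function $(\ell+4)\min\{1,N^{-1}\log_+(1/|\bar y|)\}$ has Dirichlet integral and $L^1$ norm $O(1/N)$. We smooth it and subtract a small bump supported in $1/2<|\bar y|<1$.

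For small $w$ put $f=f_0(\cdot/w)$ and $Z_\theta(s,\bar y)=(s+\theta f(\bar y),\bar y)$. Define
\[
\wt\Om(t)=X_t\big(Z_{\theta(t)}\Om(t_*)\big),\qquad \wt u=u+\dot\theta\,(f\,\na X_t\,\xi)\circ X_t^{-1}.
\]
This is a motion satisfying (1), and $d\le C\|\na f_0\|_{L^2}+O(w)$. By transversality, the part of $\p\Om(t_*)$ in the tube $|\bar y|\le w$ consists of finitely many smooth graphs $s=h(\bar y)$. They are mapped to $s=h+\theta f$. Both interfaces therefore have area at most $C\int_{|\bar y|<w}(1+|\na f|)=O(w)$ in the moving tube. By (\ref{two}), property (2) follows if we choose first $f_0$ and then $w$.

Fix one graph, with the representative $h(0)\in[-\ell-1,-1]$. For $\theta=1$ and $\bar y=w\bar Y$, its image is $s=h(w\bar Y)+f_0(\bar Y)$. On the relevant part of the ray $Y_2=0$, $Y_1>0$, we have $\p_1f_0\ne0$ and $\p_2f_0=0$. By the implicit function theorem, with $w$ as a parameter, the image contains a graph $y_1=g(s,y_2)$ over a neighborhood of $I\times\{0\}$. Moreover,
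\[
\|g(\cdot,0)\|_{C^2(I)}+\|\p_{y_2}g(\cdot,0)\|_{C(I)}=O(w).
\]
Put $\Xi(s,z,y)=x_0+s\xi+(g(s,y)\pm z)e_1+ye_2$. The new interface is an embedded surface, so (3) holds for the right sign and small $c$. Property (4) holds for small $w$.
\end{proof}

\subsection{Corrugating a ribbon}

\begin{lemma}\label{corr}
Let $(u,\Om)$ be a motion and $K\subset(0,\infty)$ a compact interval. For $t\in K$, let $\Phi_t(s,z,y)$ be smooth volume-preserving embeddings of $I\times(-c,c)^2$ such that
\[
\p_t\Phi_t=u\circ\Phi_t,\qquad \Phi_t^{-1}(\Om(t))=\{z<0\},
\]
and $|\na\Phi_t^T\na\Phi_t-\Id|<\eta\le1/2$ on the axis. Put $\gamma_t=\Phi_t(\cdot,0,0)$. Let $a(t,s)\ge0$ be smooth and supported in the interior of $K\times I$.

Then for every $\delta>0$ there is a motion, different from $(u,\Om)$ only for $t\in K$ and in the range of $\Phi_t$, such that $d\le\delta$ and
\begin{equation}\label{corrb}
\big\|T_{\wt\Om}-T_\Om-B[a(t),\gamma_t]\big\|_*+\Big|P(\wt\Om)-P(\Om)-\int_Ia\,ds\Big|\le C_0\eta\int_Ia\,ds+\delta .
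\end{equation}
Here $C_0$ is an absolute constant.
\end{lemma}

\begin{proof}
We use a small width $\ep$ and a large frequency $\lambda$. Constants are independent of both. The symbols $o(\cdot)$ and $O_\ep(\cdot)$ refer to $\lambda\to\infty$ with $\ep$ fixed. All bounds are uniform in $t\in K$ and $\vp\in\K$.

Take $0\le\beta\in C_c^\infty((-\ep,\ep))$ with $\int\beta=1$. On $R=I\times(-\ep,\ep)$ set
\[
\alpha=\frac\pi2\,a(t,s)\beta(y),\qquad G=-\lambda^{-2}\alpha\cos\lambda s,\qquad h=\p_sG .
\]
Then
\begin{equation}\label{h}
\begin{gathered}
h=\lambda^{-1}\alpha\sin\lambda s+O_\ep(\lambda^{-2}),\qquad h_s=\alpha\cos\lambda s+O_\ep(\lambda^{-1}),\\
h_{ss}=-\lambda\alpha\sin\lambda s+O_\ep(1),\qquad h_{sy}=O_\ep(1),\qquad h_y,\ h_{yy}=O_\ep(\lambda^{-1}).
\end{gathered}
\end{equation}
Define $\wt\Om(t)$ by replacing $\Phi_t\{z<0\}$ with $\Phi_t\{z<h\}$. Let $\Sigma$ and $\wt\Sigma$ be the images of the graphs $z=0$ and $z=h$ over $R$.

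\smallskip
\emph{The velocity.} Let $\zeta\in C_c^\infty(\mathbb R)$ equal one on $|z|\le1+\max\alpha$. In the coordinates $(s,z,y)$ put
\[
\psi=\zeta(\lambda z)\,\p_tG,\qquad V=(-\p_z\psi,\ \p_s\psi,\ 0).
\]
This field is divergence-free and equals $(0,\p_th,0)$ on the graph of $h$. Hence $\wt u=u+(\na\Phi_tV)\circ\Phi_t^{-1}$ is divergence-free and carries $\wt\Om$. The functions $V$, $\na V$ and $\p_tV$ are $O_\ep(1)$, and their support has volume $O_\ep(1/\lambda)$. Thus $d=o(1)$.

\smallskip
\emph{The area.} Up to sign, the vector area element of $\wt\Sigma$ is $\na\Phi^{-T}(-h_s,1,-h_y)\,ds\,dy$. For small $\ep$ and large $\lambda$, the vector $\na\Phi^{-T}(1,0,0)$ equals $\Phi_s+O(\eta)$, and $|\Phi_s|=1+O(\eta)$. Here $\Phi_s=\p_s\Phi_t$. The map $p\mapsto p\otimes p/|p|$ is even and Lipschitz. Therefore, with absolute constants,
\begin{equation}\label{normal}
n\otimes n\,d\mathcal H^2=\big(\Phi_s\otimes\Phi_s+O(\eta)\big)|h_s|\,ds\,dy+O(1)\,ds\,dy\qquad\text{on }\wt\Sigma .
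\end{equation}
Next, if $|F|\le C$ and $|\na F|\le C\ep^{1/2}\lambda$, then
\begin{equation}\label{avg}
\int_RF(s,h,y)|h_s|\,ds\,dy=\frac12\int_{-1}^1\!\int_RF\Big(s,\frac{\varsigma\alpha}\lambda,y\Big)a\beta\,ds\,dy\,d\varsigma+O(\ep^{1/2})+o(1).
\end{equation}
To see this, fix $y$ and an interval $|s-s_k|\le\pi/(2\lambda)$ with $s_k=k\pi/\lambda$. Put $\alpha_k=\alpha(t,s_k,y)$. By (\ref{h}) and the substitution $\varsigma=\sin\lambda s$, the contributions of this interval to the two integrals both equal
\[
\frac{\alpha_k}\lambda\Big(\int_{-1}^1F\Big(s_k,\frac{\varsigma\alpha_k}\lambda,y\Big)d\varsigma+O(\ep^{1/2})\Big)+o(1/\lambda).
\]
Summing in $k$ and integrating in $y$ proves (\ref{avg}), since $\int_R\alpha\le C$.

Taking $F=1$ gives $\int_R|h_s|=\int_Ia+O(\ep^{1/2})+o(1)$. Since $\Sigma$ has area $O(\ep)$, the trace of (\ref{normal}) yields
\[
P(\wt\Om)-P(\Om)=(1+O(\eta))\int_Ia\,ds+O(\ep^{1/2})+o(1).
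\]

\smallskip
\emph{The force.} We first bound the total curvature. Let $A$ be the second fundamental form of the graph of $h$. A unit tangent vector with horizontal part $(v_s,v_y)$ satisfies $v_s^2(1+h_s^2)\le5$, because $|h_y|\le1$. Hence
\[
|A|\sqrt{1+|\na h|^2}\le C\Big(\frac{|h_{ss}|}{1+h_s^2}+|h_{sy}|+|h_{yy}|\Big).
\]
By (\ref{h}), the quotient has integral $2\arctan\alpha_k+o(1)\le\pi+o(1)$ over each interval above. The essential point is that this bound does not grow with $\alpha_k$. With (\ref{curv}) we obtain
\[
\int_{\wt\Sigma}|\mathbf H|\,d\mathcal H^2+\int_\Sigma|\mathbf H|\,d\mathcal H^2\le C\ep\lambda+o(\lambda).
\]
Let $\vp\in\K$, $\kappa=\ep^{-1/2}/\lambda$ and $\vp_\kappa=e^{\kappa^2\Delta}\vp$. By Lemma \ref{test} and the second formula in (\ref{two}),
\[
|(T_{\wt\Om}-T_\Om)(\vp-\vp_\kappa)|\le C\kappa\,(\ep\lambda+o(\lambda))=C\ep^{1/2}+o(1).
\]
The function $F=\Phi_s\cdot D\vp_\kappa(\Phi)\Phi_s$ satisfies the hypotheses of (\ref{avg}), again by Lemma \ref{test}. The first formula in (\ref{two}), together with (\ref{normal}) and (\ref{avg}), gives
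\begin{multline*}
(T_{\wt\Om}-T_\Om)(\vp_\kappa)=-\frac12\int_{-1}^1\!\int_RF\Big(s,\frac{\varsigma\alpha}\lambda,y\Big)a\beta\,ds\,dy\,d\varsigma\\
+O(\eta)\int_Ia\,ds+O(\ep^{1/2})+o(1).
\end{multline*}
The curve $\gamma^{\varsigma,y}(s)=\Phi_t(s,\varsigma\alpha/\lambda,y)$ has tangent $\Phi_s+o(1)$. It lies within $C\ep+o(1)$ of $\gamma_t$ in $C^2$. By (\ref{strut}) and (\ref{cont}),
\begin{align*}
-\int_IF\Big(s,\frac{\varsigma\alpha}\lambda,y\Big)a\,ds&=\langle B[a,\gamma^{\varsigma,y}],\vp_\kappa\rangle+o(1)\\
&=\langle B[a,\gamma_t],\vp\rangle+O(\ep^{1/2})+o(1).
\end{align*}
We average this against the probability measure $\frac12\beta\,dy\,d\varsigma$. Choosing first $\ep$ and then $\lambda$ proves (\ref{corrb}).
\end{proof}

\subsection{Proof of Proposition \ref{step}}\label{assemble}

Fix $t_*>0$ and let $X_t$ be the flow with $X_{t_*}=\mathrm{id}$. Lemma \ref{truss} gives finitely many struts $B[a_i,\gamma_i]$ of total mass $b(t_*)$ such that
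\[
\Big\|r(t_*)+\sum_iB[a_i,\gamma_i]\Big\|_*<\frac{\delta(t_*)}4 .
\]
By continuity there are $\eta\in(0,1/2]$ and a compact interval $K\subset[t_*/2,2t_*]$ around $t_*$ on which $|\na X_t^T\na X_t-\Id|<\eta$ and
\begin{equation}\label{window}
\Big\|r(t)+\sum_iB[a_i,X_t\circ\gamma_i]\Big\|_*+|b(t)-b(t_*)|+C_0\eta\,b(t_*)<\frac{\delta(t)}2 .
\end{equation}
Choose a locally finite family $K_k$ of these windows whose interiors cover $(0,\infty)$. Denote the corresponding objects by $t_k$, $X^k_t$, $a_{ki}$, $\gamma_{ki}$. Let $\vartheta_k$ be a smooth partition of unity subordinate to the interiors. Let $\theta_k$ be smooth, supported in $K_k$, and equal to one on an interval containing $\operatorname{supp}\vartheta_k$ in its interior.

By (\ref{cont}), the inequality (\ref{window}) survives small changes of the segments. We move them one after another so that:
\begin{enumerate}
\item[(a)] $\gamma_{ki}$ lies on a closed geodesic $L_{ki}$ that meets $\p\Om(t_k)$, and only transversally;
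\item[(b)] the material curves $X^k_t(L_{ki})$ belonging to equal or overlapping windows are pairwise disjoint.
\end{enumerate}
This is possible. A line with rationally independent direction is dense in $\T$. For a sufficiently close rational direction, every translate of the closed geodesic therefore meets both fluids. By Sard's theorem almost every translate is transversal to the interface. Finally, almost every translate misses the finitely many relevant curves chosen before, at time $t_k$ and hence at all times.

By (b) and local finiteness, these curves have material tubes that are disjoint during overlapping windows. In each tube apply Lemma \ref{finger} with $\theta=\theta_k$. Then apply Lemma \ref{corr}, on the interval where $\theta_k=1$, with
\[
\Phi_t=X_t^k\circ\Xi,\qquad a(t,s)=\vartheta_k(t)\,a_{ki}(s).
\]
The tubes are disjoint, so the changes combine into a single motion, and the changes of $T_\Om$ and $P(\Om)$ add up.

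Multiply (\ref{window}) by $\vartheta_k(t)$, sum over $k$, and use (\ref{stab}), (\ref{corrb}) and (\ref{cont}). The quantity in the proposition is then at most $\delta(t)/2$ plus errors that tend to zero with the tolerances in the two lemmas. Each window meets only finitely many others, so the tolerances can be chosen to make these errors less than $\delta(t)/2$ for all $t$. \qed

\subsection{The starting motion}\label{start}

We say that a motion \emph{attains the data} if, as $t\to0$,
\[
\|u-u_0\|_{H^1}+|\Om\triangle\Om_0|+|P(\Om)-P(\Om_0)|+\|r\|_*\to0 .
\]
To construct one, consider the measure
\[
f=\dv(2\mu_0Du_0)-\rho_0u_0\cdot\na u_0-T_{\Om_0}.
\]
There are smooth divergence-free fields $F_k$ with
\[
\|\rho_0F_k-f\|_*+\Big|\int(\rho_0F_k-f)\Big|\to0 .
\]
Indeed, mollify $f$ and divide by $\rho_0$. Project the result onto the divergence-free fields, orthogonally in $L^2(\rho_0\,dx)$, and mollify again.

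Choose $t_k\downarrow0$ with $\sum_kt_k(\|F_k\|_{C^k}+\|F_{k+1}\|_{C^k})<\infty$. Let $F(t)$ interpolate linearly between the values $F(t_k)=F_k$, and put $u=u_0+\int_0^tF$. As $t\to0$, the velocity tends to $u_0$ and its flow tends to the identity, both in $C^\infty$. Also $\|(\rho-\rho_0)F\|_{L^1}\le Ct\|F(t)\|_{L^\infty}\to0$. It follows that $\dot m\to0$ and $\|r\|_*\to0$.

Multiply $u$ by a smooth function of time that equals one near $0$ and vanishes for $t\ge t_1/2$. The resulting motion attains the data and is eventually at rest. Hence
\begin{equation}\label{L0}
\Lambda_*=\sup_{t>0}\big(\E(t)-\E(0)+4\|r(t)\|_*\big)<\infty .
\end{equation}

\subsection{Completion of the proof}\label{iter}

Let $(u^{(0)},\Om^{(0)})$ be any motion that attains the data, and let $\Lambda$ exceed the number $\Lambda_*$ defined for it by (\ref{L0}). We construct a solution as in Theorem \ref{main}. Choose a continuous function $e\le\Lambda$ with $e(0)=0$, $e=\Lambda$ on $[\tau,\infty)$, and
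\[
e>\E^{(0)}-\E(0)+4\|r^{(0)}\|_*\qquad\text{on }(0,\infty).
\]
We build motions $(u^{(q)},\Om^{(q)})$ whose gaps $b_q=\E(0)+e-\E^{(q)}$ satisfy
\begin{equation}\label{ind}
\inf_{t\ge s}\big(b_q(t)-4\|r^{(q)}(t)\|_*\big)>0\qquad\text{for every }s>0 .
\end{equation}
This holds for $q=0$.

Given the $q$-th motion, extend the outer normal of $\Om^{(q)}(t)$ to a field $N$ with $|N|\le1$ and with $\|\dv N\|_{L^\infty}$ locally bounded in $t$. Every set $O$ satisfies $P(O)\ge\int_O\dv N$. Hence there is a positive continuous function $\omega_q$ such that
\begin{equation}\label{lsc}
|O\triangle\Om^{(q)}(t)|\le\omega_q(t)\quad\Longrightarrow\quad P(O)\ge P(\Om^{(q)}(t))-2^{-q}.
\end{equation}
Apply Proposition \ref{step} with $b=b_q/2$ and a tolerance $\delta_q$ satisfying
\[
\delta_q(t)\le2^{-q-1}\min\{1,t,\omega_0(t),\dots,\omega_q(t)\},\qquad
(1+C(t))\,\delta_q(t)\le\frac{\exp(-t)}{32}\inf_{t'\ge t}b_q(t').
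\]
Here $C(t)$ is the function in (\ref{stab}) for the $q$-th motion. The second condition controls the changes in kinetic energy and in accumulated dissipation. It gives
\[
\tfrac14b_q\le b_{q+1}\le\tfrac34b_q,\qquad \|r^{(q+1)}\|_*\le\tfrac1{32}b_q .
\]
Thus (\ref{ind}) persists. Since $b_0\le\E(0)+\Lambda$, both $b_q$ and $\|r^{(q)}\|_*$ tend to zero uniformly.

By the first condition, $u^{(q)}\to u$ in $H^1$ and $\chi^{(q)}\to\chi$ in $L^1$, uniformly on $[0,\infty)$. The limits are continuous and take the initial data. Moreover $|\Om(t)\triangle\Om^{(q)}(t)|\le\omega_q(t)$. By (\ref{lsc}) and the lower semicontinuity of the perimeter,
\[
P(\Om^{(q)}(t))\to P(\Om(t))\qquad\text{for every }t .
\]
Reshetnyak's continuity theorem \cite[Theorem 2.39]{AFP} says that $L^1$ convergence of sets, together with convergence of their perimeters, implies convergence of $\int_{\p^*\Om}g(x,n)\,d\mathcal H^2$ for every continuous $g$. So $T_{\Om^{(q)}(t)}(\vp)\to T_{\Om(t)}(\vp)$ for every $t$, and these quantities are uniformly bounded.

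Apply (\ref{frame}) to each motion, with $Y(0)=0$. The translations converge locally uniformly, so the convergences above persist locally in time. The translated motions solve the transport equation. They satisfy (\ref{weak}) up to an error at most $\int\|r^{(q)}\|_*\|D\vp\|_{L^\infty}\,dt$. Their limit is therefore a global weak solution. It satisfies $\E=\E(0)+e$, which also shows that its perimeter is continuous in time.

With the motion of Subsection \ref{start}, this proves the existence part with $\Lambda_0=\Lambda_*$. \qed

\section{Proof of the existence part in Theorem \ref{main} for matched fluids}\label{mat}

Now $\rho$ and $\mu$ are constants. By Subsection \ref{iter}, it suffices to prove the following.

\begin{prop}\label{approx}
For every $\delta\in(0,1)$ there is a motion that attains the data and satisfies $\|r(t)\|_*\le\delta$ and $\E(t)\le\E(0)+\delta$ for all $t>0$.
\end{prop}

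Write $M=\E(0)+1$. In this section $C$ depends only on $\rho$ and on the cutoff $\phi$ of Lemma \ref{test}. We put $J_n=\phi(|\na|/n)$.

Start with the motion of Subsection \ref{start}. We may now take the $F_k$ with zero mean, so that $m=0$. Choose $t_1$ so small that both bounds hold on $(0,t_1]$ with $\delta/4$. Subtract $\vartheta(t)(1-J_N)u(t_1)$ from the velocity, where $\vartheta$ is smooth, vanishes near $0$ and equals one at $t_1$. For large $N$ the bounds hold with $\delta/2$, and $u(t_1)$ is a trigonometric polynomial.

We continue the motion in stages $[t_j,t_{j+1}]$, using two small parameters $\beta,\eta\in(0,1)$.

\subsection{The approximate system}

Suppose that $u(t_j)$ is a trigonometric polynomial and $\Om(t_j)$ is smooth. Choose $n$ so large that $u(t_j)$ has spectrum in $|\xi|\le n/4$ and the second fundamental form of $\p\Om(t_j)$ is at most $\eta n$. Write $J=J_n$.

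Let $\mathcal V$ be the finite-dimensional space of divergence-free fields with zero mean and spectrum in $|\xi|\le2n$. Fix an even $p$ with $\|Dv\|_{L^\infty}\le2\|Dv\|_{L^p}$ on $\mathcal V$, where the $L^p$ norm uses the Euclidean matrix norm. We seek $U(t)\in\mathcal V$ with $U(t_j)=u(t_j)$ such that, for all divergence-free $\vp$,
\begin{equation}\label{scheme}
\begin{cases}
\displaystyle\langle\rho\,\p_tU-\mu\Delta U,\vp\rangle=\int(\rho\,u\otimes u-S):DJ\vp\,dx-T_{\Om}(J\vp),\\[2mm]
u=JU,\qquad \Om(t)=X_t(\Om(t_j)),\qquad \p_tX_t=u\circ X_t,\quad X_{t_j}=\mathrm{id},\\[1mm]
S=\beta\,\big(\|Du\|_{L^p}^p+e^{-pt}\big)^{-(p-1)/p}\,|Du|^{p-2}Du .
\end{cases}
\end{equation}
This is a locally Lipschitz ODE for $(U,X)$ in $\mathcal V\times C^k$, for each $k\ge1$. The auxiliary stress $S$ satisfies
\begin{equation}\label{S}
\|S\|_{L^1}\le\beta,\qquad \int S:Du\,dx\ge\beta\max\Big\{0,\ \frac12\|Du\|_{L^\infty}-e^{-t}\Big\}.
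\end{equation}

As in \cite{JSWY}, the scheme is arranged so that the force cancels the stretching. Take $\vp=U$. The capillary term becomes $T_\Om(u)=\frac{d}{dt}P(\Om)$ and the convection term vanishes. Thus
\begin{equation}\label{en}
\frac d{dt}\Big(\frac\rho2\|U\|_{L^2}^2+P(\Om)\Big)+\mu\|\na U\|_{L^2}^2+\int S:Du\,dx=0 .
\end{equation}
In particular, the ODE has a global solution. We end the stage at the first time $t_{j+1}$ with
\begin{equation}\label{stop}
\int_{t_j}^{t_{j+1}}\|Du\|_{L^\infty}\,dt=\eta,
\end{equation}
and set $t_{j+1}=\infty$ if there is no such time.

The operator $J$ is a contraction on $L^2$, and $U=u$ at the start of each stage. Summing (\ref{en}) over the stages gives
\[
\E(t)+\int_{t_1}^t\!\int S:Du\,dx\,ds\le\E(t_1)\le\E(0)+\delta/2 .
\]
By (\ref{S}),
\begin{equation}\label{total}
\int_{t_1}^t\|Du\|_{L^\infty}\,ds\le2+2M/\beta .
\end{equation}
In view of (\ref{stop}), there are only finitely many stages, and the last one is infinite.

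\subsection{The estimate of the residual}

Let $\vp\in\K$. Testing (\ref{scheme}) with $J\vp$ gives
\begin{equation}\label{res}
\langle r,\vp\rangle=T_\Om(\vp-J^2\vp)-\int\rho\,u\otimes u:(1-J^2)D\vp\,dx-\int S:J^2D\vp\,dx .
\end{equation}
The last term is at most $C\beta$.

For the first term we bound the curvature. The length of a solution of $\dot v=(\na u)v$ changes only through $Du$. So (\ref{stop}) gives $|\na X_t|,|(\na X_t)^{-1}|\le3$. Second derivatives of $u$ are linear combinations of first derivatives of $Du$. Bernstein's inequality therefore yields $\|\na^2u\|_{L^\infty}\le Cn\|Du\|_{L^\infty}$, and differentiating the flow equation twice gives $|\na^2X_t|\le Cn\eta$. By (\ref{curv}), $|\mathbf H|\le Cn\eta$ throughout the stage. Lemma \ref{test} and (\ref{two}) then imply
\[
|T_\Om(\vp-J^2\vp)|\le Cn\eta\cdot n^{-1}P(\Om)\le CM\eta .
\]

For the second term let $Q=1-J_{n/4}$, so that $QU(t_j)=0$. Taking $\vp=Q^2U$ in (\ref{scheme}),
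\[
\frac\rho2\frac d{dt}\|QU\|_{L^2}^2\le CM\|Q^2Du\|_{L^\infty}\le CM\|Du\|_{L^\infty}.
\]
Hence $\|Qu\|_{L^2}^2\le CM\eta$. The product $J_{n/4}u\otimes J_{n/4}u$ has spectrum in $|\xi|\le n$ and is annihilated by $1-J^2$. So the second term is at most $C\|u\|_{L^2}\|Qu\|_{L^2}\le CM\eta^{1/2}$.

Altogether $\|r\|_*\le C(\beta+CM\eta^{1/2})$ on every stage. We fix $\beta$ and $\eta$ so that this is at most $\delta/2$.

\subsection{Completion of the proof}

It remains to remove the finitely many jumps $[\p_tu]_j$ of $\p_tu$ at the times $t_j$. Add $\sum_jq_h(t-t_j)[\p_tu]_j$ to $u$, where
\[
q_h(t)=\frac{(t+h)^2}{4h}-\max\{t,0\}\quad\text{for }|t|\le h,\qquad q_h(t)=0\quad\text{otherwise}.
\]
The new velocity is $C^1$ in time. Near $t_j$, its time derivative differs by $o(1)$, as $h\to0$, from a convex combination of the two one-sided limits.

The correction tends to zero in every $C^k(\T)$ and has bounded support in time. By (\ref{total}) and the bounded spectrum, $\int_0^\infty\|u\|_{C^k}\,dt<\infty$ for all $k$. So the new flow converges to the old one in $C^2$, uniformly on $[0,\infty)$. Thus $\E$ and $T_\Om$ change uniformly little, the latter in $\|\cdot\|_*$. Since $r$ is affine in $\p_tu$, both bounds hold with $\delta$ for small $h$. This proves Proposition \ref{approx}. \qed

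\section{Proof for the non-uniqueness part of Theorem \ref{main}}\label{non}

\subsection{Branching}

Proposition \ref{step} is local in time in the following sense. Suppose that finitely many motions, together with their functions $b$, agree on $(0,T]$, and let $T'<T$. Then the new motions can be taken to agree on $(0,T']$.

To see this, use the same windows and cutoffs for all the motions in Subsection \ref{assemble}, with windows shorter than $T-T'$. On windows contained in $(0,T]$, use also the same struts, geodesics and parameters. Each requirement on these choices either excludes a null set of translates or asks that a parameter be sufficiently small or large. Finitely many motions can therefore be served at once.

Now run the iteration of Subsection \ref{iter} on several branches, with a common tolerance. At step $q$ there are finitely many branches, and they agree on $(0,\tau+2^{-q}]$. Before performing the step we add one more.

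Let $t_*=\tau+2$. Take one existing branch $(u,\Om)$, with flow $X_t$ normalized at $t_*$. Let $v$ be a nonconstant smooth divergence-free field with flow $Z$. Let $\theta\in C_c^\infty((\tau+1,\tau+3))$ with $\dot\theta(t_*)=1$. The new branch is
\[
\wt u=u+\kappa\dot\theta\,(\na X_t\,v)\circ X_t^{-1},\qquad \wt\Om(t)=X_t\big(Z_{\kappa\theta(t)}\Om(t_*)\big).
\]
It satisfies (\ref{ind}) for small $\kappa$. The number $\|\na\wt u(t_*)\|_{L^2}^2$ is a nonconstant polynomial in $\kappa$. We can thus make $\|\na\wt u(t_*)\|_{L^2}$ different from its values on all existing branches.

We require the sum of all later tolerances at $t_*$ to be less than a third of the smallest distance between these values. They then stay distinct in the limit, and they are unaffected by (\ref{frame}). We obtain infinitely many different solutions, all equal on $[0,\tau]$. This completes the proof of Theorem \ref{main}. \qed

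\subsection{Proof of Corollary \ref{dense}}

Smooth data are dense, by mollification and the coarea formula (see \cite[Theorem 3.42]{AFP}). Fix a smooth datum and a small $\Lambda>0$. Choose a starting motion with $\Lambda_*<\Lambda$ by Proposition \ref{approx}. It does not depend on $\tau$.

Since $\sum_q\delta_q(\tau)\le\tau$, the common state $(u(\tau),\Om(\tau))$ of our solutions tends to $(u_0,\Om_0)$ in $H^1\times L^1$ as $\tau\to0$. Since $\E(\tau)=\E(0)+\Lambda$, its perimeter tends to $P(\Om_0)+\Lambda$. This state is therefore as close to the datum as we wish. The restrictions of the solutions to $[\tau,\infty)$ are distinct, start from this state, and conserve $\E$. \qed

\section{Conclusion and discussions}\label{diss}

We have shown that (\ref{ns}) has global finite-energy weak solutions for all smooth data, with no varifold in the formulation. Three questions remain open. The comments below only indicate where the method stops.

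\subsection{Can we take $\Lambda=0$ for every datum?}
Proposition \ref{step} adds area, so it needs a positive energy gap. Weak-strong uniqueness \cite{FH} suggests that no gap is available under the sharp energy inequality while a classical solution exists. One would have to open a gap at the first singular time, and we do not know how to do this.

\subsection{Can we take $\Lambda_0=0$ for general fluids?}
Only Proposition \ref{approx} is missing. If $\rho$ or $\mu$ jumps, (\ref{res}) contains commutators of $J$ with these coefficients. We are unable to make them small at every time.

\subsection{Does the result hold in two dimensions?}
Lemma \ref{finger} has no planar version. A planar finger of length $\ell$ has perimeter about $2\ell$ or more, however thin it is. Our construction therefore gives no information in that case.

\appendix
\section{Fields of bounded strain and related tools}

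Fix a smooth $\phi:[0,\infty)\to[0,1]$ that equals one on $[0,1]$ and vanishes on $[2,\infty)$. The operators $J_n=\phi(|\na|/n)$ are bounded on $L^\infty$, uniformly in $n$.

\begin{lemma}\label{test}
Let $\vp\in\K$ and $\vp_\kappa=e^{\kappa^2\Delta}\vp$. Then $\vp_\kappa\in\K$, and
\begin{gather*}
\|\vp-\vp_\kappa\|_{L^\infty}\le C\kappa,\qquad \|\na D\vp_\kappa\|_{L^\infty}\le C/\kappa,\\
\|\vp-J_n^2\vp\|_{L^\infty}\le C/n,\qquad \|\vp\|_{C^{1/2}}\le C .
\end{gather*}
Consequently $\|f\|_*\le C|f|(\T)$ for every vector measure $f$, and a bounded sequence of measures that converges weakly also converges in $\|\cdot\|_*$.
\end{lemma}

\begin{proof}
We have $\Delta\vp=2\dv D\vp$, and $\na e^{s\Delta}$ has norm at most $Cs^{-1/2}$ on $L^\infty$. This gives the first two bounds. The same identity shows that the Littlewood--Paley blocks satisfy $\|\Delta_k\vp\|_{L^\infty}\le C2^{-k}$, which gives the other two. Finally, $\K$ is precompact in $C(\T)$ by the Arzel\`a--Ascoli theorem.
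\end{proof}

The H\"older bound and the second formula in (\ref{strut}) show that, for curves in a bounded subset of $C^2$,
\begin{equation}\label{cont}
\|B[a,\gamma]-B[a,\wt\gamma]\|_*\le C\|a\|_{C^1}\|\gamma-\wt\gamma\|_{C^2}^{1/2}.
\end{equation}
For a smooth set and a divergence-free $\vp$, the first variation formula reads
\begin{equation}\label{two}
T_\Om(\vp)=-\int_{\p\Om}n\cdot D\vp\,n\,d\mathcal H^2=-\int_{\p\Om}\mathbf H\cdot\vp\,d\mathcal H^2 .
\end{equation}
Let $\Psi$ be a diffeomorphism with $|\na\Psi|,|(\na\Psi)^{-1}|\le3$. The second fundamental forms of a surface $\Sigma$ and of its image satisfy
\begin{equation}\label{curv}
|A_{\Psi(\Sigma)}|\circ\Psi\le C\big(|A_\Sigma|+|\na^2\Psi|\big).
\end{equation}
This follows by differentiating $\Psi$ twice along a geodesic of $\Sigma$.

\begin{lemma}\label{truss}
Let $r$ be a vector measure, and let $b>0$ satisfy $2\|r\|_*\le b$. For every $\delta>0$ there are finitely many struts $B_i$, of total mass $b$, such that $\|r+\sum_iB_i\|_*<\delta$.
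\end{lemma}

\begin{proof}
Let $\mathcal B$ be the convex hull of the struts of mass one. Let $\overline\K$ be the closure of $\K$ in $C(\T)$, which is compact and convex. The function $\langle r+bB,\vp\rangle$ is affine in each variable and continuous in $\vp$. For such a function the minimax theorem \cite{Fan} gives
\[
\inf_{B\in\mathcal B}\ \max_{\vp\in\overline\K}\ \langle r+bB,\vp\rangle=\max_{\vp\in\overline\K}\ \inf_{B\in\mathcal B}\ \langle r+bB,\vp\rangle .
\]
It suffices to show that the right side is not positive.

Fix $\vp\in\overline\K$ and let $k=-\inf_{\mathcal B}\langle B,\vp\rangle$. Since $\mathcal B$ is invariant under translations, $\langle B,\vp_\kappa\rangle\ge-k$ for all $B\in\mathcal B$. Concentrating $a$ at a point shows that all eigenvalues of $D\vp_\kappa$ are at most $k$. Their sum is zero, so $k\ge0$ and $\|D\vp_\kappa\|_{L^\infty}\le2k$. Letting $\kappa\to0$, we get $\langle r,\vp\rangle\le2k\|r\|_*\le bk$, as required.
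\end{proof}

\end{document}
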